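\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\numberwithin{equation}{section}

\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator*{\holim}{holim}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\St}{\mathcal{S}}
\newcommand{\db}{\bar\partial}
\newcommand{\too}{\longrightarrow}

\title{Moduli for holomorphic $n$-bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

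\begin{document}

\begin{abstract}
  Holomorphic principal bundles on a compact complex manifold $M$ are
  given by cocycles, which depend on infinitely many parameters, yet
  the bundles have finite dimensional moduli. We prove the same for
  bundles whose structure group is any complex Lie $n$-group. More
  generally, the stack of maps from $M$ to any analytic $n$-groupoid is
  again presented by a finite dimensional analytic $n$-groupoid.
  Neither $M$ nor the target is assumed to be algebraic. It follows that
  the gauge group of a holomorphic $n$-bundle is a complex Lie
  $n$-group, and that the perfect complexes on any compact complex
  manifold form a locally geometric analytic stack.
\end{abstract}

\maketitle

\section{Introduction}

The transition functions of a holomorphic vector bundle range over an infinite dimensional space. On a compact base, only finitely many parameters survive gauge equivalence. Kuranishi \cite{Kur} proved the basic theorem of this kind, for complex structures. Finite dimensional versal families were then constructed for vector bundles by Forster and Knorr \cite{FK}, for principal bundles by Donin \cite{Don}, and for coherent sheaves by Siu and Trautmann \cite{ST}. Douady \cite{Dou66} showed that the holomorphic maps from a compact analytic space to any analytic space form a finite dimensional analytic space.

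Higher groupoids give these problems a common form. A holomorphic map, a principal bundle, a gerbe and a perfect complex are each described by a cocycle with values in a finite dimensional $n$-groupoid. Finite dimensional higher structure groups are now plentiful, through work of Schommer-Pries \cite{Sch}, Wolfson \cite{Wol}, and Rogers and Wolfson \cite{RW}, and Wolfson's descent theorem turns cocycles for strict Lie $n$-groups into $n$-bundles. Behrend and Getzler \cite{BG} developed higher groupoids in Banach analytic spaces with the Kuranishi theory of complexes in view. One would like to know whether all of these objects have finite dimensional moduli.

We show that they do. Theorem \ref{thm:main} states that \emph{if $M$ is a compact complex manifold and $X_\bullet$ is an analytic $n$-groupoid, then the stack of maps from $M$ to $X_\bullet$ is presented by an analytic $n$-groupoid}. There is no further hypothesis on $M$, and none on the singularities, isotropy or orbits of $X_\bullet$. The case $n=0$ is Douady's theorem. As applications, we obtain moduli stacks and finite dimensional gauge groups for holomorphic principal $n$-bundles, and a moduli stack of perfect complexes on every compact complex manifold.

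\subsection*{Outline}
Moduli spaces are usually singular, so we work with analytic spaces, and take surjective submersions as covers.

In Section \ref{sec:stacks}, we recall analytic $n$-groupoids and Pridham's comparison \cite{Pri} with geometric stacks. In Section \ref{sec:cocycles}, we introduce cocycles which extend continuously to the boundaries of a cover. Our analytic input is the uniform $\db$-estimate of Range and Siu \cite{RS}. In Section \ref{sec:straight}, we show that infinitesimal deformations of such a cocycle, and equivalences between them, can be represented on the same cover, without refining or shrinking it (Proposition \ref{prop:straight}).

In Section \ref{sec:moduli}, we apply this to a universal first order deformation. The result is a parametrix for the cocycle equations, from which we obtain a finite dimensional family that is versal at each of its points (Theorem \ref{thm:kur}), and then the main theorem. The idea of applying a construction to the universal family over a Banach space, and deducing finiteness from the compactness of restriction, is Douady's \cite{Dou66,Dou74}. Section \ref{sec:apps} contains the applications.

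In algebraic geometry, Hall and Rydh \cite{HR} proved that mapping stacks are algebraic for quasi-separated target $1$-stacks with affine stabilizers, and To\"en and Vaqui\'e \cite{TV07} constructed the moduli of perfect complexes on a smooth proper variety. The latter construction uses a saturated dg category, and the perfect complexes on $M$ form one only if $M$ is an algebraic space \cite{TV08}. Holstein and Porta \cite{HP} obtain analytic mapping stacks from algebraic ones by analytification. The representability theorem of Porta and Yu \cite{PY20} for derived analytic stacks takes geometricity of the underived stack as a hypothesis. To our knowledge, Theorem \ref{thm:main} is new for general targets already when $n=1$. We do not treat singular $M$, variations of the complex structure of $M$, or derived structures.

\section{Analytic Stacks}\label{sec:stacks}

Analytic spaces are complex, Hausdorff and locally of finite dimension. They need not be reduced or second countable. A map $p$ is a \emph{submersion} if, locally on its source, it is isomorphic to a projection $V\times\Omega\to V$, with $V$ open in the target and $\Omega$ open in some $\CC^r$. We write $T_p$ for its vertical tangent bundle. A \emph{cover} is a surjective submersion.

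For a simplicial analytic space $X$ and a finite simplicial set $K$, let $\hom(K,X)$ be the analytic space of simplicial maps from $K$ to $X$.

\begin{definition}
  Let $n\in\mathbb{N}$. An \emph{analytic $n$-groupoid} is a simplicial analytic space $X$ whose horn-filling maps
  \begin{equation*}
    \lambda^k_i\colon X_k\too\hom(\Lambda^k_i,X)
  \end{equation*}
  are covers for $k>0$ and isomorphisms for $k>n$. It is a \emph{complex Lie $n$-group} if $X_0=\ast$. In that case every $X_k$ is a complex manifold.
\end{definition}

An inclusion $K'\subset K$ is an \emph{expansion} if it is obtained by filling finitely many horns. The map $\hom(K,X)\to\hom(K',X)$ is then a cover. By the usual decomposition of prisms, if $K'\subset K$ is an expansion and $L'\subset L$ is any inclusion of finite simplicial sets, then $(L'\times K)\cup(L\times K')\subset L\times K$ is an expansion.

A \emph{stack} is a hypercomplete sheaf of $\infty$-groupoids on analytic spaces, for the topology of open covers. Limits of stacks are homotopy limits, and an \emph{epimorphism} is a map which is locally surjective on components. A simplicial analytic space $X$ \emph{presents} its colimit $|X|$. The stack $\Map(M,\X)$ sends $T$ to $\X(T\times M)$.

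\begin{definition}
  A stack is \emph{$0$-geometric} if it is an analytic space, and the identity is then an atlas. We proceed by induction.
  \begin{enumerate}
  \item A map is \emph{$n$-geometric} if its pullback to every analytic space $T$ is an $n$-geometric stack. It is \emph{smooth} if, in addition, each such pullback has an atlas which is a submersion over $T$.
  \item A stack is \emph{$(n+1)$-geometric} if its diagonal is $n$-geometric and it has an \emph{atlas}, that is, a smooth epimorphism from an analytic space.
  \end{enumerate}
\end{definition}

We use the standard formal properties of these notions (see \cite[Section 2]{PY16}). The $n$-geometric stacks are closed under fiber products. The $n$-geometric maps and the smooth maps are closed under composition and pullback, and both conditions are local on the target. A smooth map of analytic spaces is a submersion.

\begin{proposition}[Pridham]\label{prop:pri}
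  A stack is $n$-geometric if and only if it is presented by an analytic $n$-groupoid $X$. In this case, $X_0\to|X|$ is an atlas.
\end{proposition}
\begin{proof}
  We recall the argument of \cite{Pri} in our setting. The case $n=0$ is clear, so let $n>0$.

  Let $X$ be an analytic $n$-groupoid. The stack $X_0\times_{|X|}X_0$ is presented by the morphism space $P^{\geq1}X$ of \cite[Section 3]{Wol}. Its space of vertices is $X_1$, and its horn-filling maps in dimension $k$ are pullbacks of those of $X$ in dimension $k+1$. By induction, $X_0\times_{|X|}X_0$ is $(n-1)$-geometric with atlas $X_1$. Since $X_0\to|X|$ is an epimorphism and the faces $X_1\to X_0$ are covers, the diagonal of $|X|$ is $(n-1)$-geometric and $X_0$ is an atlas.

  Conversely, let $\X$ be $n$-geometric. Call a simplicial object $X$ in geometric stacks over $\X$ a \emph{resolution} if its matching maps
  \begin{equation}\label{eq:match}
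    X_k\too\hom(\partial\Delta^k,X)\times_{\X^{\partial\Delta^k}}\X
  \end{equation}
  are smooth epimorphisms for all $k$ and equivalences for $k\geq n$. The constant object $\X$ is a resolution. Given a resolution $X$, an integer $r<n$ and an atlas $S\to X_r$, put
  \begin{equation*}
    X'_k=X_k\times_{(X_r)^{\Delta([r],[k])}}S^{\Delta([r],[k])}.
  \end{equation*}
  The $k^{th}$ matching map of $X'\to X$ is a pullback of a product of copies of $S\to X_r$, indexed by the surjections $[r]\to[k]$. Thus $X'$ is a resolution.

  Suppose that $X_0,\ldots,X_{n-1}$ are $g$-geometric, where $g>0$, and that $X_r$ is not $(g-1)$-geometric. The map $S\to X_r$ is $(g-1)$-geometric, and hence so are the maps $X'_k\to X_k$ and the projection $X'_r\to S$ indexed by the identity. Passing to $X'$ therefore reduces the number of levels below $n$ which are not $(g-1)$-geometric. After finitely many steps, $X_0,\ldots,X_{n-1}$ are analytic spaces.

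  For $k\geq n$, the iterated diagonal $\X\to\X^{\partial\Delta^k}$ is $0$-geometric, so the remaining $X_k$ are analytic spaces as well. Horns are contractible, so $\lambda^k_i$ is the $k^{th}$ map \eqref{eq:match} followed by a pullback of the $(k-1)^{st}$. Thus $X$ is an analytic $n$-groupoid. It presents $\X$, because it is a hypercover of $\X$.
\end{proof}

A \emph{small extension} is a surjection $A\to A_0$ of finite dimensional local $\CC$-algebras whose kernel $\CC\epsilon$ is one dimensional. A map of stacks $\Y\to\St$ is \emph{formally smooth} if, for every small extension, the map
\begin{equation*}
  \Y(A)\too\Y(A_0)\times_{\St(A_0)}\St(A)
\end{equation*}
is surjective on components.

\begin{lemma}\label{lemma:formal}
  Let $\St$ be a stack with $(n-1)$-geometric diagonal, and let $S$ be an analytic space. A formally smooth map $S\to\St$ is smooth. If it is also surjective on isomorphism classes of $\CC$-points, then it is an atlas and $\St$ is $n$-geometric.
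\end{lemma}
\begin{proof}
  Smooth maps are formally smooth, since $A_0$-points lift along epimorphisms and extend along submersions. Given an analytic space $T$ over $\St$, choose an atlas $W$ of $T\times_{\St}S$. The map $W\to T$ is formally smooth. Each completed local ring of $W$ is therefore a power series ring over that of $T$, and we may choose the variables to be convergent. They define a germ $W\to T\times\CC^r$ which is an isomorphism on completions, hence an isomorphism. Thus $W\to T$ is a submersion. Under the second hypothesis it is surjective, so it has local sections.
\end{proof}

\section{Cocycles with Boundary Values}\label{sec:cocycles}

From now on, $M$ is a compact complex manifold, $X$ is an analytic $n$-groupoid, and $\X=|X|$.

Let $(U_i)_{i\in I}$ be an open cover of $M$, indexed by a finite ordered set. For a non-empty subset $\sigma\subset I$, put $U_\sigma=\bigcap_{i\in\sigma}U_i$, and let $\Delta^\sigma$ be the simplex with vertices $\sigma$.

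\begin{definition}\label{def:cocycle}
  A \emph{cocycle} is a family of simplicial maps $x_\sigma\colon\Delta^\sigma\to X(U_\sigma)$ which is natural in $\sigma$. A \emph{homotopy} of cocycles is a natural family of maps $\Delta^\sigma\times\Delta^1\to X(U_\sigma)$.
\end{definition}

Thus a cocycle consists of holomorphic maps $x_\sigma\colon U_\sigma\to X_{|\sigma|-1}$ compatible with faces. The diagram $\sigma\mapsto\Delta^\sigma$ is a projectively cofibrant resolution of the point. A cocycle therefore defines a point of $\holim_\sigma\X(U_\sigma)\simeq\X(M)$. Cocycles pull back along order preserving refinements, and this does not change the point. Any refinement can be made order preserving by reordering its index set.

\begin{lemma}\label{lemma:rep}
  Every map $f\colon M\to\X$ is represented by a cocycle.
\end{lemma}
\begin{proof}
  For a finite ordered cover $(V_j)$, consider the semi-simplicial space with $k$-simplices $\coprod_{j_0\leq\cdots\leq j_k}V_{j_0}\cap\cdots\cap V_{j_k}$. It lies over $\X$ by means of $f$. We map it to $X$, over $\X$, one dimension at a time. In dimension $k$, we must lift along \eqref{eq:match}. The stalks of $X$ are Kan complexes with unique horn fillers above dimension $n$, so \eqref{eq:match} is an epimorphism for all $k$ and an equivalence for $k>n$. For $k\leq n$, the lifts exist after we shrink the cover and pass to a refinement of mesh less than a Lebesgue number. For $k>n$, no refinement is needed. Now restrict to strictly increasing indices.
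\end{proof}

A \emph{ball} in $M$ is an open set which is a Euclidean ball in a holomorphic chart defined near its closure. A finite family of balls is \emph{transverse} if the boundaries of the members of each subfamily meet transversally. By Sard's theorem, any ball can be added to a transverse family after an arbitrarily small change of radius. A \emph{block} is the intersection of a non-empty transverse family of balls. In the chart of any one of these balls, a block is a finite union of domains with piecewise smooth strictly pseudoconvex boundary and with disjoint closures. The main theorem of \cite{RS} gives the following.

\begin{theorem}[Range--Siu]\label{thm:rs}
  Let $D$ be a block and let $q\geq1$. There is a linear operator $T$ which sends each bounded, smooth, $\db$-closed $(0,q)$-form $\alpha$ on $D$ to a smooth $(0,q-1)$-form with $\db T\alpha=\alpha$. It is bounded from the supremum norm to the H\"older norm of any exponent less than $1/2$.
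\end{theorem}

For an open set $D\subset M$, let $B(D)$ be the Banach algebra of continuous functions on $\overline{D}$ which are holomorphic on $D$. Let $\Xi$ be any $\CC$-linear functor from Banach spaces to vector spaces. For $U\subset M$ open, denote by $\BB_U$ and $\BB_U^\Xi$ the sheaves on $M$ associated to the presheaves
\begin{equation*}
  W\longmapsto B(U\cap W)\qquad\text{and}\qquad W\longmapsto\Xi B(U\cap W).
\end{equation*}
Then $\BB^\Xi_U$ is a $\BB_U$-module, and $\BB_M=\OO_M$. When $\Xi$ is the forgetful functor, $\BB^\Xi_U=\BB_U$.

\begin{lemma}\label{lemma:acyclic}
  If $U$ is a block, then $H^0(M,\BB^\Xi_U)=\Xi B(U)$, and $H^q(M,\BB^\Xi_U)=0$ for $q>0$.
\end{lemma}
\begin{proof}
  On a paracompact space, the \v{C}ech cohomology of a presheaf is the cohomology of the associated sheaf \cite[II.5.10]{God}. The finite covers $(V_j)$ by balls which, together with the balls defining $U$, form a transverse family are cofinal. It suffices to show that, for such a cover, the complex
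  \begin{equation}\label{eq:cech}
    0\too B(U)\too\bigoplus_jB(U\cap V_j)\too\bigoplus_{j<k}B(U\cap V_j\cap V_k)\too\cdots
  \end{equation}
  has a bounded contraction, for it then remains exact after applying $\Xi$.

  For a block $D$, let $C^q(D)$ be the normed space of smooth $(0,q)$-forms $\alpha$ on $D$ such that $\alpha$ and $\db\alpha$ are bounded. For $q=0$, require also that $\alpha$ extend continuously to $\overline{D}$. The complex
  \begin{equation*}
    0\too B(D)\too C^0(D)\too C^1(D)\too\cdots
  \end{equation*}
  has the bounded contraction given by $1-T\db$ on $C^0$ and by $T(1-T\db)$ on $C^q$, $q>0$. The analogue of \eqref{eq:cech} for each $C^q$ has a bounded contraction given by a partition of unity.

  These complexes form a finite double complex of normed spaces. All of its rows are contractible, and so are all of its columns other than \eqref{eq:cech}. Hence \eqref{eq:cech} is the quotient of a contractible complex by a degreewise split contractible subcomplex, and is contractible.
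\end{proof}

\begin{definition}
  An \emph{extension of coefficients} is one of the following systems of surjections $R_U\to R^0_U$ of sheaves of rings, indexed by the open sets $U\subset M$:
  \begin{enumerate}
  \item[(a)] $\BB_U\otimes A\to\BB_U\otimes A_0$, for a small extension $A\to A_0$;
  \item[(b)] $\BB_U\oplus\BB^\Xi_U\to\BB_U$, where $\BB^\Xi_U$ is an ideal of square zero.
  \end{enumerate}
  Denote the kernel by $J_U$. It is the $\BB_U$-module $\BB_U$ in case (a), and $\BB_U^\Xi$ in case (b).
\end{definition}

Holomorphic functions operate on $R_U$ and $R^0_U$, by composition on $\BB_U$ and by Taylor's formula on the nilpotent part. An analytic space $Y$ therefore defines a sheaf $Y(R_U)$ on $M$. If $Y$ is the zero locus of a holomorphic map $g$ on an open set $\Omega\subset\CC^N$, its sections are the $u\in R_U^N$ which take values in $\Omega$ and satisfy $g(u)=0$. In general, we glue. The stalks outside $\overline{U}$ are points. The following properties can be read off in local coordinates.
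\begin{enumerate}
\item The functors $Y\mapsto Y(R_U)$ and $Y\mapsto Y(R^0_U)$ preserve finite limits, and take covers to epimorphisms.
\item Let $y$ be a section of $Y(R^0_U)$, with image $\bar y$ in $Y(\BB_U)$. The lifts of $\bar y$ to $Y(\BB_U\oplus J_U)$ form an abelian sheaf $T_{\bar y}Y(J_U)$. It acts simply transitively on the lifts of $y$ to $Y(R_U)$, wherever these exist.
\item If $p\colon Y\to Y'$ is a submersion, then every lift of $p(y)$ comes locally from a lift of $y$, and there is an exact sequence
  \begin{equation}\label{eq:tangent}
    0\too\bar y^*T_p\otimes_{\BB_U}J_U\too T_{\bar y}Y(J_U)\too T_{p\bar y}Y'(J_U)\too0.
  \end{equation}
\end{enumerate}
In particular, $X(R_U)\to X(R_U^0)$ is stalkwise a Kan fibration of Kan complexes.

Write $\X(R_U)$ for the space of derived global sections of the simplicial sheaf $X(R_U)$. In case (a),
\begin{equation*}
  \X(R_M)=\X(\Spec A\times M)=\Map(M,\X)(A).
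\end{equation*}
Given a cover $(U_i)$, abbreviate $R_{U_\sigma}$ to $R_\sigma$, and put $R_\emptyset=R_M$. The map
\begin{equation}\label{eq:descent}
  \X(R_M)\too\holim_{\sigma\neq\emptyset}\X(R_\sigma)
\end{equation}
is an equivalence. Indeed, over $U_i$ the maps $R_\sigma\to R_{\sigma\cup\{i\}}$ are isomorphisms, so the cube of simplicial sheaves $\sigma\mapsto X(R_\sigma)$ is locally homotopy Cartesian. The same holds for $R^0$.

We define cocycles and homotopies \emph{with coefficients in $R$} as in Definition \ref{def:cocycle}, replacing $X(U_\sigma)$ by $\Gamma(M,X(R_\sigma))$. By \eqref{eq:descent}, such a cocycle $z$ defines a point $[z]$ of $\X(R_M)$. In case (a), this is the point defined by the restriction of $z$ to the open sets $\Spec A\times U_\sigma$.

\section{Straightening}\label{sec:straight}

Fix a transverse cover $(U_i)$ of $M$ by balls, and an extension of coefficients $R\to R^0$.

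\begin{definition}
  Let $z_0$ be a cocycle with coefficients in $R^0$, and let $\bar z$ be its reduction to coefficients in $\BB$. We call $z_0$ \emph{tame} if, for every $\sigma$, every $\theta\colon\Delta^k\to\Delta^\sigma$ with $k>0$, and every $i$, the pullback of $T_{\lambda^k_i}$ along $\theta^*\bar z_\sigma$ is a free $\BB_{U_\sigma}$-module.
\end{definition}

This is a finite list of conditions, since $T_{\lambda^k_i}=0$ for $k>n$.

\begin{proposition}\label{prop:straight}
  Let $z_0$ be a tame cocycle with coefficients in $R^0$, and let $\mathcal{F}$ be the homotopy fiber of $\X(R_M)\to\X(R^0_M)$ over $[z_0]$.
  \begin{enumerate}
  \item Every component of $\mathcal{F}$ contains the class of a cocycle with coefficients in $R$ which lifts $z_0$.
  \item Two such cocycles in the same component are joined by a homotopy which lifts the constant homotopy of $z_0$.
  \end{enumerate}
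\end{proposition}

The proof rests on the following lemma. It makes no assumption on $D_0$, and this is what allows $X$ to be singular.

\begin{lemma}\label{lemma:torsor}
  Let $D$ be a simplicial abelian sheaf on $M$ whose normalized complex satisfies $H^q(M,N_kD)=0$ for all $q,k\geq1$. Let $Y$ be a simplicial sheaf with an action of $D$ such that $D\times Y\to Y\times Y$ is an isomorphism. Then $\Gamma(M,Y_0)\to\pi_0R\Gamma(M,Y)$ is surjective.
\end{lemma}
\begin{proof}
  We may assume that $R\Gamma(M,Y)$ is non-empty. Then $Y$ has non-empty stalks, and is a $D$-torsor. View $D_0$ as a constant simplicial subgroup of $D$. The $D/D_0$-torsor $Y/D_0$ has a unique vertex, which identifies it with $D/D_0$. The map $Y\to D/D_0$ is stalkwise a Kan fibration, and its fiber is the constant simplicial sheaf $Y_0$. We obtain a fiber sequence
  \begin{equation*}
    \Gamma(M,Y_0)\too R\Gamma(M,Y)\too R\Gamma(M,D/D_0).
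  \end{equation*}
  Since $M$ has finite cohomological dimension, $\pi_0R\Gamma(M,D/D_0)$ has a finite filtration by subquotients of the groups $H^k(M,N_kD)$, $k\geq1$. These vanish.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:straight}]
  Use functorial factorizations in the local injective model structure \cite{Jar} to embed $X(R_\sigma)\to X(R^0_\sigma)$, by stalkwise weak equivalences, in a fibration $\widehat{X}_\sigma\to\widehat{X}^0_\sigma$ of fibrant simplicial sheaves. By \eqref{eq:descent}, a model for $\mathcal{F}$ is the Kan complex whose $k$-simplices are the natural families
  \begin{equation*}
    \xi_\sigma\colon\Delta^\sigma\times\Delta^k\too\Gamma(M,\widehat{X}_\sigma)
  \end{equation*}
  lying over $z_0$. Call $\xi_\sigma$ \emph{strict} if it factors through $\Gamma(M,X(R_\sigma))$. We must deform a vertex of $\mathcal{F}$ to a strict one, and deform an edge with strict endpoints, rel endpoints, to a strict one.

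  We treat the subsets $\sigma$ one at a time, in order of increasing size. Let $L$ be $\Delta^\sigma$ in the first case and $\Delta^\sigma\times\Delta^1$ in the second, and let $L'$ be its boundary. By induction, $\xi_\sigma$ is strict on $L'$. It suffices to deform $\xi_\sigma$ to a strict map, rel $L'$ and over $z_0$. By cofibrancy, such a deformation extends to the whole family without moving the members already treated.

  Let $Y_k$ be the sheaf of maps $L\times\Delta^k\to X(R_\sigma)$ which lie over $z_{0,\sigma}$ and are given by $\xi_\sigma$ on $L'\times\Delta^k$. Define $\widehat{Y}$ in the same way, using $\widehat{X}_\sigma$. Then $\widehat{Y}$ is fibrant, and $\xi_\sigma$ is a global vertex of it. The map $Y\to\widehat{Y}$ is a stalkwise weak equivalence, because $L$ is finite and the stalks compute the same homotopy fiber. Thus $\Gamma(M,\widehat{Y})=R\Gamma(M,Y)$, and it remains to check that Lemma \ref{lemma:torsor} applies to $Y$.

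  Let $D_k$ be the abelian sheaf of maps $L\times\Delta^k\to X(\BB_{U_\sigma}\oplus J_{U_\sigma})$ which lie over $\bar z_\sigma$ and vanish on $L'\times\Delta^k$. It acts on $Y_k$ as required. The sheaf $N_kD$ consists of the maps which vanish on
  \begin{equation*}
    (L'\times\Delta^k)\cup(L\times\Lambda^k_0)\subset L\times\Delta^k.
  \end{equation*}
  For $k\geq1$, this inclusion is an expansion. Filling one horn at a time and applying \eqref{eq:tangent}, we see that $N_kD$ is a finite iterated extension of sheaves
  \begin{equation*}
    (\theta^*\bar z_\sigma)^*T_{\lambda^l_i}\otimes J_{U_\sigma},\qquad\theta\colon\Delta^l\to\Delta^\sigma.
  \end{equation*}
  By tameness, each of these is a finite sum of copies of $J_{U_\sigma}$. Their higher cohomology vanishes by Lemma \ref{lemma:acyclic}.
\end{proof}

\section{Finite Dimensional Moduli}\label{sec:moduli}

We first describe infinitesimal gauge transformations. The inclusions
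\begin{equation*}
  \Delta^k\times\{0\}\subset(\Delta^k\times\{0\})\cup(\partial\Delta^k\times\Delta^1)\subset\Delta^k\times\Delta^1
\end{equation*}
are expansions. Applying $\hom(-,X)$ gives a tower of two submersions over $X_k$, with sections given by the constant homotopies. Restricting the tangent bundles relative to $X_k$ along these sections, we obtain a surjection of vector bundles
\begin{equation}\label{eq:H}
  H_k\too\partial H_k
\end{equation}
on $X_k$. A section of $H_k$ is an infinitesimal homotopy which starts at zero. The bundle $\partial H_k$ is the limit, over the proper faces of $\Delta^k$, of the pullbacks of the bundles $H_l$. Taking the endpoint of a homotopy maps $H_k$ linearly to the Zariski tangent space of $X_k$.

\begin{theorem}[Kuranishi families]\label{thm:kur}
  For every $f\colon M\to\X$, there are an analytic space $S$ and a formally smooth map $S\to\Map(M,\X)$ which sends a point $x\in S$ to $f$. It identifies $T_xS$ with the set of isomorphism classes of first order deformations of $f$.
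\end{theorem}
\begin{proof}\mbox{}

  {\bf Step 1: Choose two covers.}

  By Lemma \ref{lemma:rep}, $f$ is represented by a cocycle $y$ on a finite cover $(V_j)$. After shrinking the cover, each $y_\tau$ is holomorphic near $\overline{V_\tau}$. Let $C_k\subset X_k$ be the union of the finitely many compact sets $\theta^*y_\tau(\overline{V_\tau})$, where $\theta\colon\Delta^k\to\Delta^\tau$.

  There is an integer $d\geq n$ such that $M$ has arbitrarily fine pairs of transverse covers by balls $U_i\Subset U^+_i$, with no point in more than $d$ of the $U_i^+$. To see this, center the balls at the points of fine lattices in finitely many charts, and perturb the radii.

  A \emph{chart} in $X_k$ will mean an open set $W$, embedded in a Euclidean ball as the zero locus of finitely many holomorphic functions, over which the bundles $T_{\lambda^k_i}$ are trivial and \eqref{eq:H} is split with trivial kernel. For $k=0,\ldots,d$ in turn, choose finitely many charts $W$ and open sets $W^-\Subset W$ such that the $W^-$ cover $C_k$. Take them so small that, if an iterated face map sends a point of $W$ into an earlier set $W_1^-$, then it sends all of $W$ into $W_1$.

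  Now choose the balls so small that $(U_i^+)$ refines $(V_j)$, and that each map $\theta^*y_\tau$ with $k\leq d$ sends each $\overline{U_i^+}\cap\overline{V_\tau}$ into one of the sets $W^-$. Pulling back $y$ gives tame cocycles $x^+$ on $(U_i^+)$ and $x$ on $(U_i)$, with coefficients in $\BB$. For each $\sigma$ with $U_\sigma^+\neq\emptyset$, choose one of our charts
  \begin{equation*}
    W_\sigma=\{g_\sigma=0\}\subset\Omega_\sigma\subset\CC^{N_\sigma}
  \end{equation*}
  such that $W^-_\sigma$ contains the image of $x_\sigma^+$. For $\tau\subset\sigma$, the face map sends $W_\sigma$ into $W_\tau$. By Cartan's Theorem B, it extends to a holomorphic map $d_{\sigma\tau}$ from the ball $\Omega_\sigma$ to $\CC^{N_\tau}$.

  {\bf Step 2: Write the cocycle equations in a Banach space.}

  Put
  \begin{equation*}
    F=\bigoplus_\sigma B(U_\sigma)^{N_\sigma},\qquad F^+=\bigoplus_\sigma B(U^+_\sigma)^{N_\sigma}.
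  \end{equation*}
  The restriction $\rho\colon F^+\to F$ is compact, by Montel's theorem. On a neighborhood $\Omega$ of $x$ in $F$, the formula
  \begin{equation*}
    \Phi(z)=\Bigl(\bigl(g_\sigma(z_\sigma)\bigr)_\sigma,\ \bigl(d_{\sigma\tau}(z_\sigma)-z_\tau|_{U_\sigma}\bigr)_{\tau\subsetneq\sigma}\Bigr)
  \end{equation*}
  defines a holomorphic map to a finite sum $F'$ of spaces $B(U_\sigma)$. For a finite dimensional local algebra $A$, the cocycles with coefficients in $\BB\otimes A$ whose reductions lie in $\Omega$ are the solutions $z\in F\otimes A$ of $\Phi(z)=0$. After shrinking $\Omega$, all of them are tame, since $\theta^*\bar z_\sigma$ lands in the same chart as $\theta^*x_\sigma$.

  Let $P\colon F\to F'$ be the derivative of $\Phi$ at $x$. By Lemma \ref{lemma:acyclic}, the lifts of $x$ to cocycles with coefficients in $\BB\oplus\BB^\Xi$ form the kernel of $\Xi P\colon\Xi F\to\Xi F'$.

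  Let $r_\sigma$ be the rank of the kernel of \eqref{eq:H} on $W_\sigma$. By induction on $\sigma$, the splittings identify $H_{|\sigma|-1}$ over $W_\sigma$ with $\bigoplus_{\tau\subset\sigma}\OO^{r_\tau}$, compatibly with faces. In these coordinates, the endpoint map is given by holomorphic matrices $m_{\sigma\tau}$, which we extend to $\Omega_\sigma$. Put $E=\bigoplus_\sigma B(U_\sigma)^{r_\sigma}$, and for $z\in\Omega$ define
  \begin{equation*}
    \delta_z\colon E\too F,\qquad(\delta_ze)_\sigma=\sum_{\tau\subset\sigma}m_{\sigma\tau}(z_\sigma)\,e_\tau|_{U_\sigma}.
  \end{equation*}
  This operator depends continuously on $z$ in the operator norm. If $z$ is a cocycle, consider the homotopies with coefficients in $\BB\oplus\BB^\Xi$ which lift the constant homotopy of $z$ and start at the zero lift. By Lemma \ref{lemma:acyclic}, they are parametrized by $\Xi E$, and their endpoints are given by $\Xi\delta_z$. In particular, $P\delta_x=0$.

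  {\bf Step 3: Construct a parametrix.}

  We claim that there are bounded operators $h\colon F\to F^+$, $k\colon F\to E$ and $\ell\colon F'\to F$ such that
  \begin{equation}\label{eq:parametrix}
    1_F=\rho h+\delta_xk+\ell P.
  \end{equation}
  Writing $\Hom$ for bounded operators, define a functor on Banach spaces by
  \begin{equation*}
    \Xi(Q)=\Hom(F,Q)\big/\{\ell P\mid\ell\in\Hom(F',Q)\}.
  \end{equation*}
  This is a quotient of vector spaces; no closure is taken. The class $v\in\Xi F$ of the identity satisfies $(\Xi P)v=0$. It is therefore a cocycle on $(U_i)$ with coefficients in $\BB\oplus\BB^\Xi$, lifting $x$.

  The homotopy fiber $\mathcal{F}$ of Proposition \ref{prop:straight} is the same for $x$ and for $x^+$. By the first part of the proposition, applied to $(U_i^+)$, there is a cocycle $v^+\in\Xi F^+$ lifting $x^+$ in the same component as $v$. By the second part, applied to $(U_i)$, there is a homotopy from $(\Xi\rho)v^+$ to $v$ over the constant homotopy of $x$. Subtracting the constant homotopy of $(\Xi\rho)v^+$, we obtain $e\in\Xi E$ with
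  \begin{equation*}
    v-(\Xi\rho)v^+=(\Xi\delta_x)e.
  \end{equation*}
  Choose operators $h$ and $k$ representing $v^+$ and $e$. By the definition of $\Xi$, the last equation is \eqref{eq:parametrix} for some $\ell$.

  {\bf Step 4: Construct the slice.}

  Put $K=\rho h$ and $F_0=\delta_x(E)\subset\ker P$. The operator $\delta_xk$ maps $F$ into $F_0$, and by \eqref{eq:parametrix} it restricts to the Fredholm operator $1-K$ on $\ker P$. Hence $F_0$ is closed and of finite codimension in $\ker P$. Composing $\delta_xk$ with an inverse of $(1-K)|_{\ker P}$ modulo operators of finite rank, and correcting by an operator of finite rank extended to $F$ by the Hahn--Banach theorem, we obtain a projection of $F$ onto $\ker P$. There is therefore a bounded projection $G$ of $F$ onto $F_0$.

  Applying $1-G$ to \eqref{eq:parametrix} gives
  \begin{equation*}
    G+(1-G)\ell P=1-(1-G)K.
  \end{equation*}
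  The right side is a Fredholm operator. The left side is the derivative at $x$ of
  \begin{equation*}
    \Psi\colon\Omega\too F,\qquad\Psi(z)=G(z-x)+(1-G)\ell\,\Phi(z).
  \end{equation*}
  Let $\Pi$ be a projection onto the range of this derivative. By the implicit function theorem, after shrinking $\Omega$, the map $\Pi\Psi$ is a submersion onto an open subset of that range, and its zero locus $N$ is a finite dimensional complex manifold. Shrink $\Omega$ further, so that
  \begin{equation}\label{eq:onto}
    G\delta_z\colon E\too F_0\quad\text{is surjective for all }z\in\Omega.
  \end{equation}
  This is possible because it holds at $x$, and surjectivity is an open condition on operators between Banach spaces.

  Let $S\subset N$ be defined by the ideal generated by the composites of $\Phi(z)$ and $G(z-x)$ with all continuous linear functionals. A sum of coherent ideals is coherent, so $S$ is an analytic space. The equations $\Phi(z)=0$ and $G(z-x)=0$ imply $\Pi\Psi(z)=0$. Hence
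  \begin{equation}\label{eq:points}
    S(A)=\{z\in F\otimes A\mid\bar z\in\Omega,\ \Phi(z)=0,\ G(z-x)=0\}
  \end{equation}
  for every finite dimensional local algebra $A$.

  Evaluation gives holomorphic maps $N\times U_\sigma\to\Omega_\sigma$, and their restrictions to $S\times U_\sigma$ satisfy the cocycle equations. Indeed, the Taylor coefficients of these equations in the direction of $U_\sigma$ are continuous linear functionals of $\Phi(z)$. They lie in the ideal of $S$, so the equations vanish in every completed local ring of $S\times U_\sigma$. We obtain a cocycle on $S\times M$, and thus a map
  \begin{equation*}
    S\too\Map(M,\X)
  \end{equation*}
  which is given on $A$-points by $z\mapsto[z]$ and sends $x$ to $f$. By \eqref{eq:points},
  \begin{equation*}
    T_xS=\ker P\cap\ker G\cong\ker P/\delta_x(E).
  \end{equation*}
  By Proposition \ref{prop:straight}, this is the set of isomorphism classes of first order deformations of $f$.

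  {\bf Step 5: Prove formal smoothness at every point of $S$.}

  Let $A\to A_0$ be a small extension with kernel $\CC\epsilon$. Let $z_0\in S(A_0)$, with reduction $\bar z$, and let $\xi$ be a lift of $[z_0]$ to $\Map(M,\X)(A)$. Since $z_0$ is tame, Proposition \ref{prop:straight} represents this lift by a cocycle $z\in F\otimes A$ over $z_0$. As $G(z_0-x)=0$, we have $G(z-x)=\epsilon w$ for some $w\in F_0$.

  By \eqref{eq:onto}, there is $e\in E$ with $G\delta_{\bar z}e=-w$. Add $\epsilon$ times the infinitesimal homotopy $e$ to the constant homotopy of $z$. The result is a homotopy, constant over $A_0$, from $z$ to the cocycle
  \begin{equation*}
    z'=z+\epsilon\,\delta_{\bar z}e.
  \end{equation*}
  Now $G(z'-x)=0$, so $z'\in S(A)$ by \eqref{eq:points}. It lifts $z_0$, and it represents the same lift $\xi$.
\end{proof}

\begin{theorem}[Moduli of maps]\label{thm:main}
  Let $M$ be a compact complex manifold and let $X$ be an analytic $n$-groupoid. Then $\Map(M,|X|)$ is presented by an analytic $n$-groupoid. Equivalently, if $\X$ is an $n$-geometric stack, then so is $\Map(M,\X)$.
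\end{theorem}
\begin{proof}
  The two statements are equivalent by Proposition \ref{prop:pri}. We induct on $n$. For $n=0$, we use Douady's theorem \cite[Section 10.2]{Dou66}: if $Y$ is an analytic space, then the functor of holomorphic maps $T\times M\to Y$ is represented by an analytic space.

  Let $n>0$, and put $\St=\Map(M,\X)$. A map from an analytic space $T$ to $\St\times\St$ is a map $T\times M\to\X\times\X$. The stack
  \begin{equation*}
    \Y=(T\times M)\times_{\X\times\X}\X
  \end{equation*}
  is $(n-1)$-geometric. Since $\Map(M,-)$ preserves limits,
  \begin{equation*}
    T\times_{\St\times\St}\St\simeq T\times_{\Map(M,T\times M)}\Map(M,\Y).
  \end{equation*}
  This is $(n-1)$-geometric by induction, so the diagonal of $\St$ is $(n-1)$-geometric.

  Take the disjoint union of the spaces $S$ of Theorem \ref{thm:kur}, one for each isomorphism class of maps $M\to\X$. By Lemma \ref{lemma:formal}, it is an atlas for $\St$.
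\end{proof}

In particular, the maps $S\to\Map(M,\X)$ of Theorem \ref{thm:kur} are smooth. Every holomorphic family through a member of a Kuranishi family is therefore locally induced from it. There is also a version for sections.

\begin{corollary}\label{cor:sections}
  Let $Z$ be an analytic space, and let $\Y\to Z\times M$ be $n$-geometric. The stack over $Z$ whose points over $T\to Z$ are the lifts of $T\times M\to Z\times M$ to $\Y$ is $n$-geometric.
\end{corollary}
\begin{proof}
  This stack is $Z\times_{\Map(M,Z\times M)}\Map(M,\Y)$.
\end{proof}

\section{n-Bundles and Perfect Complexes}\label{sec:apps}

A complex Lie $n$-group $G$ presents the classifying stack of a group object in stacks. Principal bundles for this group object are classified by maps to $|G|$ \cite{NSS}. The moduli stack of holomorphic principal $G$-bundles on $M$ is thus
\begin{equation*}
  \Bun_G(M)=\Map(M,|G|).
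\end{equation*}

\begin{theorem}[Moduli for $n$-bundles]
  Let $G$ be a complex Lie $n$-group and let $M$ be a compact complex manifold.
  \begin{enumerate}
  \item The stack $\Bun_G(M)$ is presented by an analytic $n$-groupoid.
  \item The classifying stack of the automorphisms of any holomorphic principal $G$-bundle on $M$ is presented by a complex Lie $n$-group.
  \end{enumerate}
\end{theorem}
\begin{proof}
  The first part is a case of Theorem \ref{thm:main}. For the second, choose a presentation of $\Bun_G(M)$ and a vertex representing the bundle. Let $Y_k$ be the analytic space of $k$-simplices all of whose vertices are the given one. Then $Y$ presents the classifying stack in question, as one sees on stalks. For $k\geq2$, a horn contains every vertex, so the maps $\lambda^k_i$ of $Y$ are pullbacks of those of the presentation. It remains to show that $Y_1$ is a manifold. We adapt Cartier's argument for group schemes.

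  Let $W$ be the germ of $Y_1$ at a point $y$, put $D=\Spec\CC[\epsilon]/(\epsilon^2)$, and let $v\colon D\to W$ be a tangent vector. Since $\lambda^2_0$ is a submersion, there is a tangent vector $w$ to $Y_2$ at $s_1y$ with $d_2w=0$ and $d_1w=v$. Consider the $\Lambda^2_1$-horn over $W\times D$ whose second face is the projection to $W$ and whose zeroth face is $d_0w$. Over the closed subspace $W\cup(\{y\}\times D)$, it is filled by $s_1$ and $w$. Since $\lambda^2_1$ is a submersion, this filler extends over $W\times D$. Its first face is a vector field on $W$ with value $v$ at $y$.

  Now embed $W$ in its Zariski tangent space. If its ideal were non-zero, one of these vector fields would send an element of least order in the ideal to an element of the ideal of smaller order. Hence $W$ is smooth.
\end{proof}

\begin{example}
  These stacks need not come from their algebraic counterparts, even when $M$ is projective. Let $M$ be a projective K3 surface, and let $G=K(\CC^*,2)$. The isomorphism classes of points of $\Bun_G(M)$ form the group $H^2(M,\OO^*)$. This contains the quotient of $H^2(M,\OO)\cong\CC$ by a finitely generated subgroup, while the group of algebraic $\mathbb{G}_m$-gerbes on $M$ is torsion.
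\end{example}

We turn to perfect complexes. Let $\Perf^{[a,b]}$ be the stack which sends $T$ to the $\infty$-groupoid of complexes of $\OO_T$-modules that are locally quasi-isomorphic to complexes of finite free modules in degrees $a,\ldots,b$. The next lemma is the analytic form of a result of To\"en and Vaqui\'e \cite{TV07}; see also \cite{BG,HP}.

\begin{lemma}\label{lemma:perf}
  The stack $\Perf^{[a,b]}$ is $(b-a+1)$-geometric.
\end{lemma}
\begin{proof}
  Geometricity of the diagonal is a local question, so let $E$ and $E'$ be complexes of vector bundles on $T$ in degrees $a,\ldots,b$. The stack of maps from $E$ to $E'$ is presented by the Dold--Kan construction, over $T$, on
  \begin{equation*}
    \Hom^{a-b}(E,E')\too\cdots\too\Hom^{-1}(E,E')\too Z^0,
  \end{equation*}
  where $Z^0\subset\Hom^0(E,E')$ is the analytic subspace of chain maps. Its horn-filling maps in dimension $k$ are bundles with fiber $\Hom^{-k}(E,E')$, so it is an analytic $(b-a)$-groupoid. The quasi-isomorphisms form an open subset of $Z^0$ which is invariant under homotopy. Thus the diagonal is $(b-a)$-geometric.

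  Let $S$ be the disjoint union, over the graded vector spaces $\CC^{r_a}\oplus\cdots\oplus\CC^{r_b}$, of the analytic spaces of differentials $d$ with $d^2=0$. It surjects onto the $\CC$-points of $\Perf^{[a,b]}$. Over a local ring, a bounded complex of finite free modules is the sum of a minimal complex and a contractible one, and quasi-isomorphisms of minimal complexes are isomorphisms. Suppose that a point $E_0\in S(A_0)$ is lifted to a perfect complex over $A$, with minimal model $E$. Then $E_0$ is the sum of $E\otimes_AA_0$ and a contractible complex, compatibly with the given equivalence, and both summands lift to $A$. Hence $S\to\Perf^{[a,b]}$ is formally smooth, and Lemma \ref{lemma:formal} applies.
\end{proof}

Let $\Perf(M)$ be the stack which sends $T$ to the $\infty$-groupoid of perfect complexes on $T\times M$. Its $\CC$-points are the objects of the bounded derived category of complexes on $M$ with coherent cohomology.

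\begin{theorem}
  For every compact complex manifold $M$, the stack $\Perf(M)$ is the union of the open substacks $\Map(M,\Perf^{[a,b]})$, and each of these is presented by an analytic $(b-a+1)$-groupoid.
\end{theorem}
\begin{proof}
  The locus where a perfect complex on $T\times M$ has amplitude in $[a,b]$ is open, and these loci exhaust $T\times M$. Since $M$ is compact, the same is true of the sets of $t\in T$ for which this locus contains $\{t\}\times M$. Now apply Lemma \ref{lemma:perf} and Theorem \ref{thm:main}.
\end{proof}

The proof does not require global resolutions by holomorphic vector bundles. It also applies to complexes twisted by a holomorphic $\CC^*$-gerbe on $M$, whether or not the gerbe is torsion. The twisted perfect complexes of amplitude $[a,b]$ are the sections of a stack over $M$ which is locally equivalent to $M\times\Perf^{[a,b]}$. By Corollary \ref{cor:sections}, they form a $(b-a+1)$-geometric stack.

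\end{document}
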